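\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Bdd}{\mathcal{B}}
\newcommand{\Cpct}{\mathcal{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ca}{$C^*$-algebra}
\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{qstIntro}[thmIntro]{Question}

\title{Real rank of stable multiplier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the real rank of the multiplier algebra of every $\sigma$-unital, stable \ca.
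It is at most one, and it is zero precisely when the algebra has real rank zero, trivial $K_1$-group, and a certain cancellation property for projections.

We deduce that the second and third Brown-Pedersen conjectures fail for a simple, separable, nuclear \ca, and we compute the real rank of the stable multiplier and corona algebra of every von Neumann algebra.
This answers a question and confirms a conjecture of Thiel.
\end{abstract}

\maketitle

\section{Introduction}

When Brown and Pedersen introduced the real rank of \ca{s}, they asked when real rank zero passes from $A$ to its multiplier algebra $M(A)$.
For $\sigma$-unital $A$, this amounts to a Weyl-von Neumann theorem for self-adjoint multipliers.
They made three conjectures in \cite[Remarks~3.22]{BP91}:
\begin{enumerate}
\item if $A$ is an AF-algebra, then $\rr(M(A))=0$;
\item if $\rr(A)=0$ and $K_1(A)=0$, then $\rr(M(A))=0$;
\item if $\rr(A)=0$, then $\rr(M(A)/A)=0$.
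\end{enumerate}

Lin proved (2) for $\sigma$-unital algebras of stable rank one, which settles (1), and he proved (3) if the algebra is also simple \cite[Theorems~10 and~15]{Lin93}.
Zhang proved (2) and (3) for $\sigma$-unital, simple, purely infinite algebras \cite[Corollary~2.6]{Zha92}.
Thiel \cite{Thi24} then found a separable, nuclear counterexample to (2) and (3).
The obstruction in his example lives in a proper quotient, and he asked whether a simple, separable counterexample with trivial $K_1$-group exists.

Such an algebra can neither be purely infinite nor have stable rank one.
Simple algebras of real rank zero outside these two classes were constructed only very recently, by An, Gong and Liu \cite{AGL1,AGL2}.
Building on their work, we answer Thiel's question.

\begin{thmIntro}[\ref{prp:Simple}]
\label{thmA}
There is a simple, separable, nuclear, stably finite \ca{} $A$ with $\rr(A)=0$ and $K_1(A)=0$ such that
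\[
\rr(M(A))=\rr(M(A)/A)=1.
\]
\end{thmIntro}

The obstruction now lies in the Murray-von Neumann monoid $V(A)$.
We say that $A$ has \emph{chain cancellation} if for all sequences $(x_n)_{n\geq0}$ and $(y_n)_{n\geq0}$ in $V(A)$ such that $x_0$ and $y_0$ agree in $K_0(A)$ and
\[
x_n+x_{n+1}=y_n+y_{n+1}\qquad(n\geq0),
\]
there is an even $N$ with $x_0+\dots+x_N=y_0+\dots+y_N$.
For stable algebras, this is exactly the hypothesis missing from conjecture (2).

\begin{thmIntro}[\ref{prp:Main}]
\label{thmB}
Let $A$ be a $\sigma$-unital, stable \ca. Then
\[
\rr(M(A))=\begin{cases}
0,&\text{if $\rr(A)=0$, $K_1(A)=0$ and $A$ has chain cancellation},\\
1,&\text{otherwise}.
\end{cases}
\]
\end{thmIntro}

The three conditions imply $\rr(M(A))=0$ also when $A$ is not stable (Theorem~\ref{prp:Sufficient}), which recovers the cases of (2) due to Lin and Zhang.
The upper bound needs no assumption on the real rank of $A$.
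It does need stability: Brown \cite[3.16]{Bro16} found a separable \ca{} of real rank one whose multiplier algebra has infinite real rank.

Thiel computed the real rank of $M(N\otimes\Cpct)$ for countably decomposable factors~$N$, completing results of Zhang, and he conjectured a formula for general von Neumann algebras in \cite[Remark~6.7]{Thi24}.
We prove this formula.

\begin{thmIntro}[\ref{prp:VNA}]
\label{thmC}
Let $N$ be a von Neumann algebra.
Then $M(N\otimes\Cpct)$ and $M(N\otimes\Cpct)/(N\otimes\Cpct)$ have real rank one if $N$ has a nonzero summand of type $\mathrm{I}_\infty$ or $\mathrm{II}_\infty$, and they have real rank zero otherwise.
\end{thmIntro}

We also obtain $\rr(\Bdd\otimes\Bdd)=\rr(\Bdd\otimes_{\max}\Bdd)=1$, which answers a question of Osaka \cite[Question~3.3]{Osa99}; see Corollary~\ref{prp:Tensor}.

Unlike Thiel's nonsimple example, the algebra in Theorem~\ref{thmA} has nonzero $K_0$-group, since it is stably finite.
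We leave the following open.

\begin{qstIntro}
Is there an algebra as in Theorem~\ref{thmA}, necessarily not stably finite, with $K_0(A)=0$?
Does $\rr(M(A))\leq1$ hold for every $\sigma$-unital, not necessarily stable \ca{} of real rank zero?
\end{qstIntro}

\subsection*{Methods}

For the upper bound, we perturb a self-adjoint pair by maps into its approximate cokernel, together with their adjoints.
Brown used perturbations of this kind for pairs that are unimodular modulo an ideal \cite[Theorem~3.12]{Bro16}.
We remove that assumption by combining three copies of the cokernel so that the adjoint terms cancel.

To prove real rank zero, we use chain cancellation to lift unitaries, as Perera \cite{Per00} did with weak cancellation.
We then produce almost central projections from the theorem of Kachkovskiy and Safarov \cite{KS16}, which is used for a similar purpose in \cite[Lemma~3.2]{AGL2}.
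The relevance of the $K$-theory of hereditary subalgebras of $M(A)$ goes back to Lin \cite{Lin91,Lin93} and Zhang \cite{Zha92}.

For Theorem~\ref{thmA}, we take a crossed product and the form of the inductive limit from \cite{AGL2}.
We add an extension that kills $K_1$, and a sequence of projections that violates chain cancellation in the limit.
The results that we need from this preprint are stated in Theorem~\ref{prp:AGL}.
Theorems~\ref{thmB} and~\ref{thmC} do not depend on it.

\subsection*{Conventions}

We write $\Cpct$ and $\Bdd$ for the compact and the bounded operators on $\ell^2$, and $\pi\colon M(A)\to M(A)/A$ for the quotient map.
Ideals are closed and two-sided.
The forced unitization of $A$ is $A^+$.
For unital $M$, we set $M^\infty:=\ell^\infty(M)/c_0(M)$, which contains $M$ as the constant sequences.

\section{Preliminaries on real rank zero}

In this section, we collect the general results that are used below.

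A self-adjoint tuple $(h_0,\dots,h_n)$ in a unital \ca{} $M$ is \emph{unimodular} if $\sum_jh_j^2$ is invertible, and $\rr(M)\leq n$ means that such tuples are dense among all self-adjoint $(n+1)$-tuples.
The real rank of a nonunital algebra is that of its unitization.

\begin{pgr}
The following facts are standard; see \cite{BP91}.
Real rank zero passes to hereditary subalgebras, quotients, matrix algebras, inductive limits, and products of unital algebras.
If $\rr(A)=0$, then projections lift from quotients of $A$, and $A$ has an approximate unit of projections.
If $A$ is also $\sigma$-unital, this can be taken to be an increasing sequence starting with any given projection.
In particular, $K_0(A)$ is the Grothendieck group of $V(A)$.

By \cite[Proposition~4]{LR95}, if $I\subseteq E$ is an ideal with $\rr(I)=0$ and $K_1(I)=0$, then
\begin{equation}
\label{eq:Ext}
\rr(E)=0\quad\Longleftrightarrow\quad\rr(E/I)=0.
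\end{equation}
\end{pgr}

\begin{pgr}
\label{pgr:Index}
Let $I$ be an ideal in a unital \ca{} $E$, and assume that $I$ has an approximate unit of projections.
Let $x\in E$ be invertible modulo $I$.
If $p$ is far enough out in the approximate unit, then $(1-p)x^*x(1-p)$ is invertible in $(1-p)E(1-p)$.
The polar decomposition of $x(1-p)$ then gives a partial isometry $w\in E$ with
\[
1-w^*w=p,\qquad q:=1-ww^*\in I.
\]
It lifts the unitary part of $x+I$, and the index of $x+I$ is $[p]-[q]\in K_0(I)$.
\end{pgr}

\begin{thm}[{Lin \cite[Lemma~2.2]{Lin96}, \cite[Theorem~5]{Lin93}}]
\label{prp:Lin}
Let $E$ be a unital \ca{} with $\rr(E)=0$ and $K_1(E)=0$.
Then $\GL(E)$ is connected, and the unitaries with finite spectrum are dense in the unitary group of $E$.
\end{thm}

\begin{thm}[{Kachkovskiy-Safarov \cite[Theorem~1.1]{KS16}}]
\label{prp:KS}
There is a universal constant $C$ with the following property.
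If $E$ is unital with $\rr(E)=0$, then the distance from $z\in E$ to the normal elements with finite spectrum is at most
\[
C\Big(\|[z,z^*]\|^{1/2}+\sup_{\mu\in\CC}\dist\big(z-\mu,\GL_0(E)\big)\Big),
\]
where $\GL_0(E)$ is the identity component of $\GL(E)$.
\end{thm}

The next lemma is proved for AF-ideals in \cite[Lemma~4.1]{AGL2}.

\begin{lma}
\label{prp:Lifting}
Let $\rho\colon E\to B$ be a surjective morphism of unital \ca{s} whose kernel has real rank zero and trivial $K_1$-group.
\begin{enumerate}
\item Every full projection in $B$ lifts to a full projection in $E$.
\item If $x\in E$ is self-adjoint and $\rho(x)$ is a limit of invertible, self-adjoint elements, then so is $x$.
\end{enumerate}
\end{lma}
\begin{proof}
By \eqref{eq:Ext}, preimages of finite-dimensional subalgebras have real rank zero.

(1) If $e\in B$ is a full projection, then $\rho^{-1}(\CC e)$ generates $E$ as an ideal.
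Since $E$ is unital, some member of an approximate unit of projections for $\rho^{-1}(\CC e)$ is full in $E$.
Its image is $e$.

(2) After lifting a small perturbation, we may assume that $|\rho(x)|\geq\delta>0$.
Set $g:=\max(|x|,\delta)^{-1/2}$.
Then $\rho(gxg)$ is a symmetry, so $gxg$ lies in a unital subalgebra of real rank zero.
Hence $gxg$ is a limit of invertible, self-adjoint elements, and so is $x$.
\end{proof}

\section{An upper bound for stable multiplier algebras}

In this section, we show that $\rr(M(A))\leq1$ if $A$ is $\sigma$-unital and stable.
We use only the following property.

\begin{dfn}
A unital \ca{} $M$ has \emph{separated isometries} if for every finite set $F\subseteq M$ and $\eta>0$ there are isometries $v_1,\dots,v_5\in M$ such that $\|v_r^*xv_s\|<\eta$ for all $x\in F$ and $r\neq s$.
\end{dfn}

\begin{prp}
\label{prp:Separated}
If $M$ has separated isometries, then $\rr(M)\leq1$.
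\end{prp}
\begin{proof}
Let $h_0,h_1\in M$ be self-adjoint.
It suffices to approximate $(h_0,h_1)$ by unimodular, self-adjoint pairs in $M^\infty$, since almost all terms of a self-adjoint lift of such a pair are unimodular.

Given $\eta>0$, set
\[
c:=-(h_0+\ii\eta)^{-1}h_1,\qquad g_1:=(1+c^*c)^{-1/2},\qquad g_0:=cg_1.
\]
Then $g_0^*g_0+g_1^*g_1=1$, and $h_0g_0+h_1g_1=-\ii\eta g_0$ has norm at most $\eta$.
Choose isometries $v_1,\dots,v_5$ for $\eta$ and the set of products $x^*y$ with $x,y\in\{1,h_0,h_1,g_0,g_1\}$.
For $j=0,1$, put
\[
k_j:=g_jv_1,\qquad l_j:=g_jv_2,\qquad m_j:=g_jv_3,\qquad e_j:=v_{4+j}.
\]
Doing this for $\eta=1,\frac12,\frac13,\dots$ gives elements of $M^\infty$, denoted by the same letters, with these properties:
\begin{enumerate}[(a)]
\item $e_0$ and $e_1$ are isometries;
\item $k_0^*k_0+k_1^*k_1=1$ and $k_0^*h_0+k_1^*h_1=0$, and likewise for $(l_0,l_1)$ and $(m_0,m_1)$;
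\item $x^*y=0$ whenever $x$ and $y$ lie in different ones of the five sets
\[
\{k_0,k_1\},\quad\{l_0,l_1\},\quad\{m_0,m_1\},\quad\{e_0,h_0e_0\},\quad\{e_1,h_1e_1\}.
\]
\end{enumerate}
Set $y:=(1-e_0e_0^*-e_1e_1^*)(h_0e_0+h_1e_1)$ and
\begin{align*}
z_0&:=(k_0-l_1)e_0^*+2l_0e_1^*+m_0y^*,\\
z_1&:=2k_1e_0^*+(l_1-k_0)e_1^*+m_1y^*.
\end{align*}
Since $y^*$ annihilates $e_j$, $k_j$, $l_j$ and $m_j$, we have
\begin{equation}
\label{eq:z}
z_0e_0+z_1e_1=0,\qquad e_j^*z_j=0,\qquad z_jk_j=z_jl_j=z_jm_j=0.
\end{equation}
We claim that for every $\varepsilon>0$ the elements
\[
h_j':=h_j+5\varepsilon(z_j+z_j^*)+\varepsilon(e_j+e_j^*)\qquad(j=0,1)
\]
form a unimodular pair.
If they do not, then some unital representation of $M^\infty$ contains a unit vector $\xi$ with $h_0'\xi=h_1'\xi=0$.
Set $\xi_j:=e_j^*\xi$.
We expand $\sum_jk_j^*h_j'\xi=0$, and the same expression for $l$ and $m$, using (b), (c) and \eqref{eq:z}.
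This gives
\begin{align*}
(1+k_1^*k_1)\xi_0&=k_1^*k_0\xi_1-\tfrac15(k_0^*\xi_0+k_1^*\xi_1),\\
(1+l_0^*l_0)\xi_1&=l_0^*l_1\xi_0-\tfrac15(l_0^*\xi_0+l_1^*\xi_1),\\
y^*\xi&=-\tfrac15(m_0^*\xi_0+m_1^*\xi_1).
\end{align*}
Every operator $k$ satisfies $\|(1+k^*k)^{-1}k^*\|\leq\frac12$.
The first two equations therefore show that $s:=\|\xi_0\|+\|\xi_1\|$ satisfies $s\leq\frac12s+\frac25s$.
Thus $\xi_0=\xi_1=0$.
The third equation now gives $(h_0e_0+h_1e_1)^*\xi=y^*\xi=0$.
Using \eqref{eq:z} again, we get
\[
0=\sum_je_j^*h_j'\xi=(h_0e_0+h_1e_1)^*\xi+2\varepsilon\xi+\varepsilon(e_0^*\xi_0+e_1^*\xi_1)=2\varepsilon\xi,
\]
a contradiction.
\end{proof}

\begin{thm}
\label{prp:Upper}
If $A$ is $\sigma$-unital and stable, then $M(A)$ has separated isometries.
In particular, $\rr(M(A))\leq1$.
\end{thm}
\begin{proof}
Choose isometries $s_1,s_2,\ldots\in M(A)$ with $\sum_ms_ms_m^*=1$, and positive elements $d_1,d_2,\ldots\in A$ with $\sum_nd_n^2=1$, both sums converging strictly.
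Then $\|s_m^*a\|\to0$ for every $a\in A$.

Let $F=F^*\subseteq M(A)$ be finite, and let $\eta>0$.
Enumerate the pairs $(r,n)$ with $1\leq r\leq5$ and $n\geq1$ as $(r_k,n_k)_{k\geq1}$.
Inductively choose $m_1<m_2<\dots$ such that
\[
\|s_{m_k}^*xs_{m_l}d_{n_l}\|<2^{-k-l}\eta\qquad(l<k,\ x\in F).
\]
The sum $v_r:=\sum_{\{k:r_k=r\}}s_{m_k}d_{n_k}$ converges strictly to an isometry.
For $r\neq s$ and $x\in F$ we have $\|v_r^*xv_s\|\leq\sum_{k\neq l}2^{-k-l}\eta<\eta$.
\end{proof}

\begin{cor}
\label{prp:Tensor}
Let $A$ be $\sigma$-unital and stable.
\begin{enumerate}
\item If $A$ is an ideal in $E$, then $\rr(E)\leq\max\{1,\rr(E/A)\}$.
\item If $D$ is unital, then every $C^*$-tensor product of $M(A)$ and $D$ has real rank at most one.
In particular, $\rr(\Bdd\otimes\Bdd)=\rr(\Bdd\otimes_{\max}\Bdd)=1$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) We have $\rr(E)\leq\max\{\rr(M(A)),\rr(E/A)\}$ by \cite[Proposition~2.3]{Thi23}.

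(2) Approximating by sums of elementary tensors, and using isometries of the form $v_r\otimes1$, we see that the tensor product has separated isometries.
The quotient $\Bdd\otimes\Bdd$ of $\Bdd\otimes_{\max}\Bdd$ has nonzero real rank by \cite[Corollary~1.2]{Osa99}.
\end{proof}

Statement (1) was proved by Brown \cite[Corollary~3.15]{Bro16} when $A$ is separable and has both an approximate unit of projections and the corona factorization property.

\section{Multiplier algebras with real rank zero}

In this section, we prove Theorem~\ref{thmB}.
In the first three results, $A$ is a nonunital, $\sigma$-unital \ca{} with real rank zero and chain cancellation.

\begin{lma}
\label{prp:LiftUnitary}
Let $f\in M(A)$ be positive, set $G:=\overline{fM(A)f}$, and let $x\in1+G$.
Assume that $\pi(x)$ is invertible and has index zero in $K_0(A)$.
Then the unitary part of $\pi(x)$ lifts to a unitary in $1+G$.
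\end{lma}
\begin{proof}
The ideal $H:=G\cap A=\overline{fAf}$ of $G$ is $\sigma$-unital and has real rank zero.
We work in $G^+$.
The nonzero spectrum of $\pi(x-1)$ is the same in $G/H$ as in $M(A)/A$, so $x$ is invertible modulo $H$.
Choose $w\in1+G$ and $p,q\in H$ as in \ref{pgr:Index}.
By assumption, $[p]=[q]$ in $K_0(A)$.

Let $p=r_0\leq r_1\leq\dots$ be an approximate unit of projections for $H$.
The projections $r_n':=1-w(1-r_n)w^*$ form another increasing approximate unit for $H$.
We have $r_0'=q$, and $r_n'-r_m'\sim r_n-r_m$ for $n\geq m$.
Fix a small $\delta>0$.
Passing to a subsequence that retains $r_0$, we may assume that
\[
\|(1-r_{n+1})r_n'\|<\delta,\qquad\|(1-r_{n+1}')r_n\|<\delta\qquad(n\geq0).
\]
Put $s_n:=r_n'$ for even $n$, put $s_n:=r_n$ for odd $n$, and let $r_{-1}=s_{-1}=0$.
If $\delta$ is small enough, then $s_n-s_{n-1}$ is close to a projection, and the classes $y_n\in V(A)$ of these projections satisfy $y_n+y_{n+1}=[s_{n+1}-s_{n-1}]$.
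With $x_n:=[r_n-r_{n-1}]$, we obtain
\[
x_0=[p],\qquad y_0=[q],\qquad x_n+x_{n+1}=y_n+y_{n+1}\quad(n\geq0).
\]
For even $N$, we have $x_0+\dots+x_N=[r_N]$ and $y_0+\dots+y_N=[r_N']$.
Chain cancellation thus provides some $N$ and $v\in H$ with $v^*v=r_N$ and $vv^*=r_N'$.
Then $w(1-r_N)+v$ is the required unitary.
\end{proof}

\begin{lma}
\label{prp:Strict}
Let $u\in M(A)$ be a unitary, and set $c:=|u-1|$.
Then $u$ is the strict limit of a sequence of unitaries in $1+\overline{cAc}$.
\end{lma}
\begin{proof}
Set $G:=\overline{cM(A)c}$, which contains $u-1$.
Let $a\in A$ be strictly positive, and let $0<\eta<\frac12$.
Choose a positive contraction $d\in A$ such that $k:=c(1-d)c$ satisfies $\|ka\|\leq\eta^2$.
Let $g\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\eta]$ and to $1$ on $[2\eta,\infty)$.
Set
\[
f:=g(k),\qquad x:=1+f(u-1)f.
\]
Since $\pi(k)=\pi(c^2)$, we have $\|\pi(x-u)\|\leq\sqrt{2\eta}<1$.
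Hence $\pi(x)$ is invertible, and its index is zero because $\pi(u)$ lifts to a unitary.
Lemma~\ref{prp:LiftUnitary} gives a unitary
\[
U\in1+\overline{fM(A)f}\subseteq1+G\quad\text{with}\quad\|\pi(U-u)\|\leq2\sqrt{2\eta}.
\]
Every $s\in\overline{fM(A)f}$ satisfies $s=s\max(k,\eta)^{-1}k$, and so $\|sa\|\leq\eta\|s\|$.
In particular, $(U-1)a$ and $(U^*-1)a$ have norm at most $2\eta$.

Letting $\eta\to0$, we obtain unitaries $U_n\in1+G$ with $U_n\to1$ strictly and $\|\pi(uU_n^*)-1\|\to0$.
For large $n$, lift a logarithm to get self-adjoint $t_n\in G$ with $\|t_n\|\to0$ and $\pi(e^{\ii t_n})=\pi(uU_n^*)$.
The unitaries $e^{-\ii t_n}uU_n^*$ lie in $1+(G\cap A)$ and converge strictly to $u$.
\end{proof}

\begin{prp}
\label{prp:Cut}
Assume in addition that $K_1(A)=0$.
Let $h\in M(A)$ be a positive contraction, let $e\in A$ be a projection, and let $\varepsilon>0$.
Then there is a projection $p\in A$ with $p\geq e$ and $\|[p,h]\|<\varepsilon$.
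\end{prp}
\begin{proof}
Fix a large integer $k$.
For a self-adjoint element $b$, set
\[
b^\pm:=b\pm\ii\,(k^{-2}-b^2)_+^{1/2}.
\]
These elements are normal and satisfy $|b^\pm|=\max(|b|,1/k)$ and $\|b^\pm-b\|\leq1/k$.
For $l=0,\dots,k$, define
\[
b_l:=h-\tfrac lk,\qquad u_l:=b_l^+(b_l^-)^{-1},\qquad H_l:=\overline{|u_l-1|A|u_l-1|}.
\]
The unitary $u_l$ is a function of $b_l$ that takes the value $1$ outside $(-\frac1k,\frac1k)$.
Therefore
\begin{equation}
\label{eq:Strip}
\|yb_l^-\|=\|y\|/k\qquad(y\in H_l).
\end{equation}

Let $\eta>0$.
Take an increasing approximate unit of projections that starts with~$e$.
Its convex hull contains a quasicentral approximate unit.
Using this and Lemma~\ref{prp:Strict} alternately, we choose positive contractions $d_1,\dots,d_{k+1}\in A$ and unitaries $v_{j,l}\in1+H_l$, for $1\leq j<k$ and $0\leq l\leq k$, such that:
\begin{enumerate}[(a)]
\item $d_1e=e$, $d_{j+1}d_j=d_j$ and $\|[d_j,h]\|<\eta$ for all $j$;
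\item $(v_{j,l}-u_l)d_j$ and $d_j(v_{j,l}-u_l)$ have norm less than $\eta$;
\item $(v_{j,l}-1)(1-d_{j+1})$ and $(1-d_{j+1})(v_{j,l}-1)$ have norm less than $\eta$.
\end{enumerate}
Set
\[
d:=\tfrac1k(d_1+\dots+d_k),\qquad h':=d_{k+1}hd_{k+1},\qquad z:=h'+\ii d\in A.
\]

\textbf{Claim:} \textit{If $\eta$ is small enough, then $\dist(z-\mu,\GL(A^+))\leq6/k$ for all $\mu\in\CC$.}

If $\mu$ is outside $[0,1]+\ii[0,1]$, then $z-\mu$ is invertible.
Every point of this square lies within $2/k$ of a point $\lambda=\frac lk+\ii\frac{k-j}k$ with $j,l$ as above.
Fix such a point, and set
\[
b:=h'-\tfrac lk,\qquad x:=d-\tfrac{k-j}k,\qquad v:=v_{j,l},\qquad z':=vb^-+\ii x\in A^+.
\]
Note that $z-\lambda=b+\ii x$.
We let $\eta$ run through a null sequence and view all these elements in $M(A)^\infty$, where (a)--(c) hold without error.
Since there are only finitely many $\lambda$, it suffices to show that in this algebra $z'$ is invertible and $\|z'-(z-\lambda)\|\leq3/k$.

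The elements $d_i$ are central in $C^*(1,h,v,d_1,\dots,d_{k+1})$, by (b) for $i\leq j$ and by (c) for $i>j$.
In an irreducible representation they are thus scalars, and $d_i\neq0$ implies $d_{i+1}=1$.
There are three cases.
\begin{itemize}
\item If $x>0$, then $d_j\neq0$. Hence $v=u_l$ and $b=b_l$, so $z'=b_l^++\ii x$.
\item If $x<0$, then $d_{j+1}\neq1$. Hence $v=1$, so $z'=b^-+\ii x$.
\item If $x=0$, then $z'=vb^-$.
\end{itemize}
In each case $z'$ is invertible.
Further, in each irreducible representation we have $v=1$ or $d_{k+1}=1$, whence $(v-1)b^-=(v-1)b_l^-$.
By \eqref{eq:Strip},
\[
\|z'-(z-\lambda)\|\leq\|(v-1)b^-\|+\|b^--b\|\leq3/k.
\]
This proves the claim.

Choose $\eta\leq1/k$ so small that the claim holds and $\|[z,z^*]\|\leq k^{-2}$.
Set $\gamma:=8C/k$, which we may assume to be less than $\frac12$.
By Theorems~\ref{prp:Lin} and~\ref{prp:KS}, there are commuting, self-adjoint elements $h'',d''\in A^+$ with finite spectrum such that $\|h''-h'\|<\gamma$ and $\|d''-d\|<\gamma$.
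The spectral projection $p$ of $d''$ for $(\frac12,\infty)$ belongs to $A$.
From $(1-d)e=0$ and $d(1-d_{k+1}^2)=0$ we get
\[
\|(1-p)e\|\leq2\gamma,\qquad\|p(1-d_{k+1}^2)\|\leq2\gamma.
\]
Since $h-h'=(1-d_{k+1}^2)h+d_{k+1}[d_{k+1},h]$ and $ph''(1-p)=0$, it follows that
\[
\|[p,h]\|=\|ph(1-p)\|\leq3\gamma+\eta.
\]
For large $k$, a small perturbation of $p$ dominates $e$ and has the desired property.
\end{proof}

\begin{thm}
\label{prp:Sufficient}
Let $A$ be a $\sigma$-unital \ca{} with $\rr(A)=0$, $K_1(A)=0$ and chain cancellation.
Then $\rr(M(A))=0$.
\end{thm}
\begin{proof}
We may assume that $A$ is nonunital.
Let $h\in M(A)$ be a positive contraction, and let $\varepsilon>0$.
Applying Proposition~\ref{prp:Cut} repeatedly, we find an approximate unit of projections $0=p_0\leq p_1\leq\dots$ with $\|[p_n,h]\|<2^{-n}\varepsilon$.
With $f_n:=p_n-p_{n-1}$, we have
\[
\Big\|h-\sum_nf_nhf_n\Big\|\leq\sum_n\|[f_n,h]\|\leq2\varepsilon.
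\]
The element $\sum_nf_nhf_n$ lies in the subalgebra $\prod_nf_nAf_n$ of $M(A)$, which has real rank zero.
Hence $h$ is a limit of self-adjoint elements with finite spectrum.
\end{proof}

We turn to the converse.

\begin{prp}
\label{prp:Necessary}
Let $A$ be a stable \ca{} with $\rr(M(A))=0$.
Then $\rr(A)=0$, $K_1(A)=0$, and $A$ has chain cancellation.
\end{prp}
\begin{proof}
Clearly $\rr(A)=0$.
Let $J$ be an ideal in $M(A)$.
Projections lift from matrix algebras over $M(A)/J$, so $K_1(J)$ embeds into $K_1(M(A))$.
The latter group vanishes by \cite[Theorem~10.2]{Weg93}.
Thus $K_1(A)=0$, and by Morita invariance $K_1(RM(A)R)=0$ for every projection $R\in M(A)$.

Let $(x_n)_n$ and $(y_n)_n$ be as in the definition of chain cancellation, and choose $z\in V(A)$ with $x_0+z=y_0+z$.
By stability, there are pairwise orthogonal projections $p,q,c,p_1,p_2,\ldots\in A$ with classes $x_0,y_0,z,x_1,x_2,\dots$ such that $P:=\sum_{n\geq1}p_n$ converges strictly.
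Similarly, choose a strictly convergent sum $Q=\sum_{n\geq0}q_n$ of orthogonal projections with $[q_n]=y_n$.
Pairing the terms with indices $2n$ and $2n+1$ shows that $p+P\sim Q$.
Pairing those with indices $2n+1$ and $2n+2$ shows that $Q\sim q+P$.
We obtain partial isometries $W,V\in M(A)$ with
\[
W^*W=p+P,\quad WW^*=q+P,\quad V^*V=q+c,\quad VV^*=p+c.
\]
Then $u:=(V+P)(W+c)$ is a unitary in $RM(A)R$, where $R:=p+P+c$.

By Theorem~\ref{prp:Lin}, there is a unitary $u'\in RM(A)R$ with finite spectrum and $\|u-u'\|<\frac14$.
Each spectral projection of $u'$ cuts out a subalgebra of $A$ with real rank zero.
Hence $RAR$ has an approximate unit of projections that commute with~$u'$.
Perturbing one of them, we find a projection $f=p+t+c$ with $t\in PAP$ and $\|ufu^*-f\|<1$.
Conjugating by $V+P$, we deduce that
\[
\|W(p+t)W^*-(q+t)\|<1.
\]
Thus $x_0+[t]=y_0+[t]$.
For large, even $N$, we have
\[
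[t]\leq x_1+\dots+x_N=y_1+\dots+y_N,
\]
and therefore $x_0+\dots+x_N=y_0+\dots+y_N$.
\end{proof}

\begin{thm}
\label{prp:Main}
Let $A$ be a $\sigma$-unital, stable \ca.
Then $\rr(M(A))=0$ if $\rr(A)=0$, $K_1(A)=0$ and $A$ has chain cancellation, and $\rr(M(A))=1$ otherwise.

If $\rr(A)=0$ and $K_1(A)=0$, then $\rr(M(A)/A)=\rr(M(A))$.
\end{thm}
\begin{proof}
The first statement combines Theorems~\ref{prp:Upper} and~\ref{prp:Sufficient} with Proposition~\ref{prp:Necessary}.
The second follows from \eqref{eq:Ext}, since $\rr(M(A)/A)\leq\rr(M(A))\leq1$.
\end{proof}

\section{Weak cancellation and von Neumann algebras}

In this section, we evaluate the criterion in two situations.
Both use the following observation.
If $(x_n)_n$ and $(y_n)_n$ are as in the definition of chain cancellation, then $x:=x_0+x_1+x_2$ and $y:=y_0+y_1+y_2$ agree in $K_0(A)$.
Moreover, $y_0\leq x_0+x_1$ and $x_0\leq y_0+y_1$, which gives
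\begin{equation}
\label{eq:Two}
y\leq2x,\qquad x\leq2y.
\end{equation}

An algebra has \emph{weak cancellation} if projections that generate the same ideal $I$ and agree in $K_0(I)$ are equivalent \cite{BP14}.
Under this assumption, the obstruction in Thiel's examples is the only one.

\begin{cor}
Let $A$ be a $\sigma$-unital, stable \ca{} with real rank zero and weak cancellation.
Then $\rr(M(A))=0$ if and only if $K_1(A/I)=0$ for every ideal $I\subseteq A$.
\end{cor}
\begin{proof}
The algebra $M(A/I)$ is a quotient of $M(A)$ by \cite[Theorem~10]{Ped86}, so the forward implication follows from Proposition~\ref{prp:Necessary}.
Conversely, the assumption gives $K_1(A)=0$ and makes each map $K_0(I)\to K_0(A)$ injective.
By \eqref{eq:Two}, $x$ and $y$ generate the same ideal.
Hence $x=y$, and Theorem~\ref{prp:Sufficient} applies.
\end{proof}

\begin{thm}
\label{prp:VNA}
Let $N$ be a von Neumann algebra, and set $A:=N\otimes\Cpct$. Then
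\[
\rr(M(A))=\rr(M(A)/A)=\begin{cases}
1,&\text{if $N$ has a nonzero summand of type $\mathrm{I}_\infty$ or $\mathrm{II}_\infty$},\\
0,&\text{otherwise}.
\end{cases}
\]
\end{thm}
\begin{proof}
We have $\rr(A)=0$ and $K_1(A)=0$.
By Theorem~\ref{prp:Main}, it remains to decide when $N$ has chain cancellation.

In the first case, there is a nonzero, finite projection $p\in N$ with $p\oplus1\sim1$.
Consider the sequences $([p],0,[p],0,\dots)$ and $(0,[p],0,[p],\dots)$.
Their sums up to index $2m$ are $(m+1)[p]$ and $m[p]$.
These are distinct, since finite sums of finite projections are finite.
Thus chain cancellation fails.

In the second case, $N$ is the direct sum of a finite algebra and an algebra of type~$\mathrm{III}$, and we treat these separately.
If $N$ is finite, then $V(N)$ is cancellative.
If $N$ has type $\mathrm{III}$, then $2x=x$ for all $x\in V(N)$.
Then \eqref{eq:Two} gives $x\leq y\leq x$, and so $x=y$ by the Schr\"oder-Bernstein theorem for projections.
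\end{proof}

\section{A simple counterexample}

In this section, we prove Theorem~\ref{thmA}.
We start from an algebra $B$ with a $K_1$-class that is not supported in a certain full corner.
We turn this class into a failure of chain cancellation in a residually finite-dimensional algebra $L$, and then pass to a simple inductive limit.

\begin{thm}[An-Gong-Liu \cite{AGL2}]
\label{prp:AGL}
There are a separable, unital, nuclear \ca{} $D$ with real rank zero, stable rank one and no nonzero finite-dimensional representations, an automorphism $\alpha$ of $D$, and a full projection $q\in D$, such that \textup{(1)} and \textup{(2)} hold.
\begin{enumerate}
\item For every $\ell\geq1$, the unit of $D$ is not subequivalent to $\bigoplus_{j=0}^{\ell-1}\alpha^j(q)$.
\item Let $\Omega$ be the group of dyadic integers, and set
\[
B:=C(\Omega,D)\rtimes_\beta\ZZ,\qquad\beta(f)(t):=\alpha^{-1}(f(t-1)).
\]
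Let $P\in M_s(D)$ be a projection, let $e\in D$ be a full projection, and let $x\in PM_s(B)P$ be self-adjoint.
Then $x\oplus0$ is a limit of invertible, self-adjoint elements of $(P\oplus e)M_{s+1}(B)(P\oplus e)$.
\end{enumerate}
Moreover:
\begin{enumerate}
\setcounter{enumi}{2}
\item There is a unital subalgebra $T\subseteq\prod_{j\geq1}M_{2^j}$ with a surjective morphism $T\to\mathcal{O}_2$ whose kernel is an AF-algebra containing $\bigoplus_jM_{2^j}$.
\end{enumerate}
\end{thm}

Here $D$ is viewed as the constant functions in $C(\Omega,D)$.
The existence of $D$ and statement (1) are Proposition~2.1 and (3.1) in \cite{AGL2}, which rest on \cite{AGL1}.
Statement (2) is Lemma~3.2 there.
Statement (3) is deduced in \cite[Section~4]{AGL2} from work of Roch on finite sections of $\mathcal{O}_2$.

Let $u\in B$ be the canonical unitary.
The next argument is extracted from the proof of \cite[Lemma~3.1]{AGL2}.

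\begin{lma}
\label{prp:Support}
Let $t$ be a projection over $B$ with $t\precsim q$.
Then no unitary in the corner of $t$ represents $[u^*]\in K_1(B)$.
\end{lma}
\begin{proof}
We may assume that $t=q$.
Represent $B$ on the Hilbert module $\ell^2(\ZZ,D)$ by
\[
(f\xi)(j)=\alpha^j(f(j))\xi(j),\qquad(u\xi)(j)=\xi(j-1).
\]
The projection $F$ onto the coordinates $j\geq0$ commutes with $B$ modulo compact operators.
Compression by $F$ therefore defines an index map $K_1(B)\to K_0(D)$, and it sends $[u^*]$ to $[1]$.

If $w$ is a unitary in $qBq$, then $FwF$ is unitary modulo compact operators on $\bigoplus_{j\geq0}\alpha^j(q)D$.
By \ref{pgr:Index}, its index is $[r]-[r']$, where $r=\bigoplus_{j<\ell}\alpha^j(q)$ for some $\ell$ and $r'$ is a projection in $D\otimes\Cpct$.
If $[w]=[u^*]$, then $[1]+[r']=[r]$ in $K_0(D)$.
Since $D$ has stable rank one, this gives $1\precsim r$, contrary to Theorem~\ref{prp:AGL}(1).
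\end{proof}

\begin{lma}
\label{prp:Cover}
There is a separable, nuclear, unital subalgebra $L\subseteq\prod_jM_{2^j}$ with $K_1(L)=0$ and a surjective morphism $\rho\colon L\to B$ such that $I:=\ker\rho$ contains $\bigoplus_jM_{2^j}$ and satisfies $\rr(I)=0$ and $K_1(I)=0$.
\end{lma}
\begin{proof}
Orthogonal projections whose classes generate $K_0(B)$ define a morphism $c_0\to B\otimes\Cpct$ that is surjective on $K_0$.
Let $Z$ be its mapping cone.
The six-term sequence of $0\to SB\otimes\Cpct\to Z\to c_0\to0$ shows that $K_1(Z)=0$ and that $K_1(B)\cong K_0(SB)\to K_0(Z)$ is injective.

By \cite[Proposition~8.4.5]{Ror02}, the separable, nuclear algebra $Z$ is $KK$-equivalent to a stable Kirchberg algebra $J$.
The inclusion $SB\otimes\Cpct\to Z$ thus gives an element of $KK^1(B,J)$.
By \cite[17.6.5 and 19.5.7]{Bla98}, it is represented by an extension
\[
0\to J\to E\to B\to0
\]
whose index map $K_1(B)\to K_0(J)$ is injective.
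Since $K_1(J)=0$, we get $K_1(E)=0$.

The algebra $E^+$ is separable and nuclear, so it embeds unitally into $\mathcal{O}_2$ by \cite[Theorem~2.8]{KP00}.
Let $L$ be its preimage in the algebra $T$ from Theorem~\ref{prp:AGL}(3).
Then $L$ is an extension of $E^+$ by an AF-algebra.
It is therefore separable and nuclear, with $K_1(L)=0$.
Let $\rho$ be the composition of $L\to E^+$ with the unital map $E^+\to B$.
Its kernel has a composition series whose factors are an AF-algebra, $J$ and $\CC$.
These have real rank zero and trivial $K_1$-group, and by \eqref{eq:Ext} so does $I$.
\end{proof}

By \ref{pgr:Index}, $u$ lifts to a partial isometry $v\in L$.
Set $a:=1-v^*v$ and $b:=1-vv^*$.
These are projections in $I$ that agree in $K_0(L)$.

\begin{lma}
\label{prp:Obstruction}
If $t$ is a projection over $L$ with $\rho(t)\precsim q$, then $a\oplus t\not\sim b\oplus t$.
\end{lma}
\begin{proof}
Suppose that $w^*w=a\oplus t$ and $ww^*=b\oplus t$.
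Then $(v\oplus0)+w$ is a unitary in the corner of $1\oplus t$.
Its image under $\rho$ is $u\oplus w'$, where $w'$ is a unitary in the corner of $\rho(t)$.
Since $K_1(L)=0$, we get $[w']=[u^*]$, contrary to Lemma~\ref{prp:Support}.
\end{proof}

\begin{thm}
\label{prp:Simple}
There is a simple, separable, unital, nuclear, stably finite \ca{}~$A_\infty$ with real rank zero and trivial $K_1$-group that does not have chain cancellation.
Consequently, $A:=A_\infty\otimes\Cpct$ satisfies
\[
\rr(M(A))=\rr(M(A)/A)=1.
\]
\end{thm}
\begin{proof}
\textit{Step 1: A chain in $V(L)$.}
Let $\pi_j\colon L\to M_{2^j}$ be the coordinate maps.
For $m\geq0$, let $z_m\in I$ be the unit of the first $m$ summands of $\bigoplus_jM_{2^j}$, which is central in $L$.
Set $a_m:=[a(1-z_m)]$ and $b_m:=[b(1-z_m)]$ in $V(L)$.
For each $j$, the projections $\pi_j(a)$ and $\pi_j(b)$ have the same rank.
Hence $a_m=a_{m+1}+c_m$ and $b_m=b_{m+1}+c_m$ for a common element $c_m$.
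Define
\[
(x_m,y_m):=\begin{cases}(a_m,b_m),&m\text{ even},\\(b_m,a_m),&m\text{ odd}.\end{cases}
\]
Then $x_m+x_{m+1}=y_m+y_{m+1}$ for all $m$, and $x_0=[a]$ and $y_0=[b]$ agree in $K_0(L)$.

\smallskip
\textit{Step 2: The inductive system.}
Choose integers $1\leq j_n\leq n$ such that every positive integer occurs infinitely often.
Let $r_n\colon V(L)\to\ZZ$ be the rank under $\pi_{j_n}$.
Starting with $e_0:=q$ and $\Psi_0:=\mathrm{id}$, we inductively choose full projections $e_n\in D$ with full lifts $Q_n\in L$, and we define additive maps $\Psi_n\colon V(L)\to V(L)$ by
\[
\Psi_n(x):=\Psi_{n-1}(x)+\kappa_n(x)[Q_n],\qquad\kappa_n:=r_n\circ\Psi_{n-1}.
\]

Assume that $\Psi_{n-1}$ and $e_{n-1}$ are given.
The map $\kappa_n$ is a combination of $r_1,\dots,r_n$ with nonnegative integer coefficients.
Therefore $\kappa_n(x_m)=\kappa_n(y_m)$ for all $m$, and this number is zero for $m\geq n$.
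In particular,
\[
k_n:=\sum_{m\geq0}\kappa_n(x_m)<\infty.
\]
The algebra $e_{n-1}De_{n-1}$ has real rank zero and no nonzero finite-dimensional representations.
By \cite[Proposition~5.7]{PR04}, it contains a full copy of $M_{k_n+1}$.
This gives a full projection $e_n\in D$ with $(k_n+1)[e_n]\leq[e_{n-1}]$.
Lemma~\ref{prp:Lifting}(1) provides a full lift $Q_n$.
By induction, we have
\begin{equation}
\label{eq:Budget}
k_1[e_1]+\dots+k_n[e_n]\leq[q]\qquad(n\geq1).
\end{equation}

Now set
\[
P_0:=1_L,\qquad m_n:=\rank\pi_{j_n}(P_{n-1}),\qquad P_n:=P_{n-1}\oplus Q_n^{\oplus m_n}.
\]
Let $A_n$ be the corner of $P_n$ in the corresponding matrix algebra over $L$.
The map $\pi_{j_n}$ induces a unital representation $\sigma_n\colon A_{n-1}\to M_{m_n}$.
Define unital embeddings
\[
A_{n-1}\to A_n,\qquad x\mapsto x\oplus(\sigma_n(x)\otimes Q_n),
\]
and let $A_\infty$ be the inductive limit.
Each $P_n$ is full, so $V(A_n)=V(L)$ and $K_1(A_n)=0$.
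Under this identification, the map $A_0\to A_n$ induces $\Psi_n$.
Each $A_n$ is separable, nuclear and residually finite-dimensional.
Hence $A_\infty$ is separable, nuclear and stably finite, with $K_1(A_\infty)=0$.

\smallskip
\textit{Step 3: Simplicity and real rank zero.}
We argue as in \cite[Section~5]{AGL2}.
Let $x\in A_n$, let $j\geq1$, and choose $\ell>n$ with $j_\ell=j$.
Then the image of $x$ in $A_\ell$ has $\pi_j(x)\otimes Q_\ell$ as a direct summand, up to a scalar unitary in the last block.
If $x\neq0$, we can choose $j$ with $\pi_j(x)\neq0$, and then this image is full.
Thus $A_\infty$ is simple.

Next, let $x\in A_n$ be self-adjoint and not invertible, and let $\varepsilon>0$.
For some $j$, the matrix $\pi_j(x)$, acting on the range of $\pi_j(P_n)$, has an eigenvalue $\lambda$ with $|\lambda|<\varepsilon$.
For $\ell$ as above, the image of $x$ in $A_\ell$ is unitarily equivalent to $y\oplus\lambda Q_\ell$, where $y$ is a self-adjoint element in the corner of $P:=P_{\ell-1}\oplus Q_\ell^{\oplus(m_\ell-1)}$.
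Since $\rho(P)$ is a projection over $D$, Theorem~\ref{prp:AGL}(2) shows that $\rho(y\oplus0)$ is a limit of invertible, self-adjoint elements of $\rho(A_\ell)$.
The kernel of $\rho$ on $A_\ell$ is a full corner in a matrix algebra over $I$, so it has real rank zero and trivial $K_1$-group.
By Lemma~\ref{prp:Lifting}(2), $y\oplus0$ is a limit of invertible, self-adjoint elements of $A_\ell$.
Hence $\rr(A_\infty)=0$.

\smallskip
\textit{Step 4: Failure of chain cancellation.}
Suppose that $A_\infty$ has chain cancellation, and apply it to the images of the sequences from Step~1.
Since $V(A_\infty)=\varinjlim V(A_n)$, there are an even $N$ and some $n$ with
\[
\Psi_n(x_0+\dots+x_N)=\Psi_n(y_0+\dots+y_N).
\]
We have $x_1+\dots+x_N=y_1+\dots+y_N$ and $\kappa_i(x_m)=\kappa_i(y_m)$.
The equation therefore reads $[a]+[t]=[b]+[t]$, where
\[
[t]=x_1+\dots+x_N+\sum_{i=1}^n\kappa_i(x_0+\dots+x_N)[Q_i].
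\]
The classes $x_m$ vanish under $\rho$, and the coefficient of $[Q_i]$ is at most $k_i$.
By \eqref{eq:Budget}, we get $\rho(t)\precsim q$.
This contradicts Lemma~\ref{prp:Obstruction}.

The statement about $A$ now follows from Theorem~\ref{prp:Main}.
\end{proof}

\end{document}
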